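\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ad}{\mathbf A_k}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}

\title{Manin's conjecture for Ch\^atelet varieties of any dimension}
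\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L/k$ be an arbitrary non-trivial extension of number fields. We prove Manin's conjecture, with Peyre's constant and equidistribution, for natural projective models of
\[ N_{L/k}(\xi)=f(u), \]
whenever the non-constant polynomial $f$ has at most two distinct roots outside $k$. The degree of $f$ and the multiplicities of its roots are unrestricted. Destagnol's theorem on Ch\^atelet surfaces is a special case with $k=\Q$, $L=\Q(i)$ and $\deg f\le4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a number field with absolute Galois group $\Gamma$, let $L/k$ be a field extension of degree $n\ge2$, and let $F$ be a non-zero binary form over $k$ of degree $nm$, with $m\ge1$. Writing $x=(u,v)$, consider the $n$-dimensional variety
\[
U:\quad N_{L/k}(\xi)=F(x)\neq0,\qquad (x,\xi)\sim(\lambda x,\lambda^m\xi).
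\]
We allow $F$ to have multiple factors, so every equation $N_{L/k}(\xi)=f(u)$ with $f$ non-constant is birational to some $U$. If $n=m=2$ and $F$ is separable, $U$ is an open subset of a Ch\^atelet surface.

We compactify $U$ as follows. The torus $G=R_{L/k}\Gm$ has cocharacter lattice $\Z^n$. Put $\deg\nu=\nu_1+\dots+\nu_n$. Take a $\Gamma$-stable quasi-projective fan with support $\{\deg\nu\ge0\}$ and with the following two properties.
\begin{itemize}
\item[(A1)] There is a function $h$, given on each cone by an integral linear form, such that the primitive generator of each ray has $(\deg,h)=(0,1)$ or $(1,0)$.
\item[(A2)] Some cone is generated by a basis of $\{\nu\in\Z^n:\deg\nu=0\}$.
\end{itemize}
On the associated toric variety $Y$ the norm extends to a proper map $t:Y\to\A^1$. We call
\[
V=\{(x,y)\in(\A^2\smallsetminus0)\times Y:\ t(y)=F(x)\}/\Gm
\]
a \emph{Ch\^atelet variety}. It is a projective model of $U$, with a fibration $\pi:V\to\PP^1$. There are two main examples.

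(i) For any $L$, take the domains of linearity of $h=\sum_j\max(0,-\nu_j)$. The rays are generated by the vectors $\mathbf e_i$ and $\mathbf e_i-\mathbf e_j$. Then $V$ is the hypersurface $N_{L/k}(z)=F(x)N_{L/k}(w)$ in a bundle with fibre $R_{L/k}\PP^1$.

(ii) For $L/k$ cyclic, index the coordinates by $\Z/n\Z$ and take the domains of linearity of $h=\sum_j\max_{0\le l<n}(-\nu_j-\dots-\nu_{j-l+1})$. A maximal cone is obtained by choosing $\mathbf e_j$ or $\mathbf e_{j+1}-\mathbf e_j$ for each $j$, the first choice being made at least once. Such vectors form a basis of $\Z^n$. So for separable $F$ the variety $V$ is a smooth pencil of Severi--Brauer varieties, of the kind studied by V\'arilly-Alvarado and Viray \cite{VV}.

For $n=2$ and separable $F$, both examples give the usual conic bundle surface.

We shall see that $V$ is Gorenstein with canonical singularities. An adelic metric on the big line bundle $\omega_V^{-1}$ gives a height $H$. In example (i) with $k=\Q$ and $u,v$ coprime integers, one such height is
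\[
H=\|x\|^2\cdot\N(\text{denominator ideal of }\xi)\prod_{\sigma:L\to\mathbb C}\max\Big(1,\frac{|\sigma\xi|}{\|x\|^m}\Big),\qquad \|x\|=\max(|u|,|v|).
\]
Choose a resolution $\widetilde V\to V$ which is an isomorphism over the smooth locus. Let $V^\circ\subset\widetilde V$ be the complement of the divisors of positive discrepancy. Thus $V^\circ=V$ if $V$ is smooth. Let $b$ be the rank of $(\Pic V^\circ_{\bar k})^\Gamma$, let $\tau_H$ be the Tamagawa measure, and put
\[
\alpha=\frac1{(b-1)!}\int_{\mathrm{Eff}(V^\circ)^\vee}e^{-\langle\omega^{-1},y\rangle}dy,\qquad\beta=\#(\Br V^\circ/\Br k).
\]
The conjecture of Manin and Peyre \cite{Pe}, extended to singular varieties by Batyrev and Tschinkel \cite{BT2}, predicts the main term $\alpha\beta\,\tau_H(V^\circ(\Ad)^{\Br})B(\log B)^{b-1}$. See also \cite[\S2.5]{LS}.

For Ch\^atelet surfaces over $\Q$ with $L$ imaginary, Browning \cite{Br} obtained an upper bound of the right order. For $L=\Q(i)$ the conjecture was proved, according to the factorisation of $F$, by La Bret\`eche, Browning and Peyre \cite{BBP}, La Bret\`eche and Browning \cite{BB}, La Bret\`eche and Tenenbaum \cite{BTe}, and Destagnol \cite{De}. The last of these papers, which is our starting point, treats two linear forms times a quadratic form irreducible over $\Q(i)$. Woo \cite{Wo} has since obtained an asymptotic formula for every Ch\^atelet surface over $\Q$, without identifying the constant in general.

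When $F$ has exactly two distinct zeros, $U$ is a torsor under a torus and the methods of Batyrev and Tschinkel \cite{BT1,BT2} apply. Beyond this, work on general norm forms has concerned the existence of rational points. See \cite{BHB,DSW} for quadratic $f$, and \cite{BM} for $f$ split over $\Q$. Achenjang and Woo \cite{AW} have recently studied prime values of linear forms together with a quadratic form, with applications to weak approximation.

We extend Destagnol's theorem to every base field, every norm form and any number of linear factors.

\begin{theorem}\label{main}
Let $V$ be a Ch\^atelet variety over a number field $k$. Suppose that at most two of the distinct zeros of $F$ in $\PP^1(\bar k)$ are not defined over $k$. Then, for every anticanonical height $H$ and every continuous function $\varphi$ on $V(\Ad)$,
\[
\sum_{P\in U(k),\ H(P)\le B}\varphi(P)=\Big(\alpha\beta\int_{V^\circ(\Ad)^{\Br}}\varphi\,d\tau_H+o(1)\Big)B(\log B)^{b-1}\qquad(B\to\infty).
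\]
In particular, the Manin--Peyre conjecture holds for $V$.
\end{theorem}

\begin{corollary}\label{cor}
For such $F$, the Brauer--Manin obstruction is the only obstruction to the Hasse principle and weak approximation on $\widetilde V$.
\end{corollary}

\noindent\emph{Remark.} We expect the hypothesis on $F$ to be unnecessary, but we cannot remove it. Doing so would extend Corollary \ref{cor} to all equations $N_{L/k}(\xi)=f(u)$. In particular, the theorem does not recover the cases of \cite{BB,BTe,Wo} with three or four irrational zeros.

\medskip
The proof does not pass to torsors. We count points in each fibre of $\pi$ by Poisson summation, following \cite{BT1}. We then sum the leading constants over the base, as Frei, Loughran and Sofos \cite{FLS} did to obtain lower bounds for conic bundles. This leads to a correlation of unbounded multiplicative functions, which is evaluated in Theorem \ref{corr}.

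For linear forms over $\Q$, such correlations were studied by Matthiesen \cite{Ma} and by Loughran and Matthiesen \cite{LM}, using the method of Green and Tao \cite{GT}. We remove the quadratic factor by a bilinear argument in the quadratic field, an idea used by Frantzikinakis and Host \cite{FH} and by Green and Sawhney \cite{GS}. We prove the Gowers uniformity that we need directly, by a version of the degree lowering of Peluse and Prendiville \cite{PP}. The translation from Hecke characters to Brauer classes is modelled on the toric case treated by Loughran \cite{Lo}.

\section{Estimates for sums of multiplicative functions}

Let $d=[k:\Q]$, let $\fo$ be the ring of integers, $\Delta_k$ the discriminant, and $q_v$ the norm of a finite place $v$. Local Haar measures give $\fo_v$ mass $1$. They are Lebesgue measure on $\R$ and twice Lebesgue measure on $\mathbb C$. For an \'etale algebra $E$, write $C_E$ for its id\`ele class group and $\Xi(E)$ for the group of finite order characters of $C_E$. We make the following hypotheses, denoted \textbf{NH}.

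\begin{enumerate}
\item The fields $K_1,\dots,K_r$, with $r\ge1$, are equal to $k$, except that $K_r$ may be quadratic over $k$. Put $n_i=[K_i:k]$. The maps $\ell_i:k^2\to K_i$ are $k$-linear and surjective, they send $\fo^2$ into $\fo_{K_i}$, and $F_0=\prod_iN_{K_i/k}(\ell_i)$ is separable.
\item $E_i$ is a product of $b_i\ge1$ finite extensions of $K_i$, and $\theta_i\in\Xi(E_i)$.
\item $S$ consists of the places of $k$ above a finite set of places of $\Q$ containing $\infty$. Outside $S$, the algebras $E_i/k$ and the characters $\theta_i$ are unramified, and $F_0$ has non-zero separable reduction.
\item $g_i$ is a multiplicative function on the ideals of $\fo_{K_i}$. It equals $1$ on powers of primes above $S$. For the other primes,
\[
g_i(\fp^j)\ll(j+1)^{O(1)},\qquad g_i(\fp)=\sum_{\mathfrak P\mid\fp,\ \N\mathfrak P=\N\fp}\theta_i(\mathfrak P)+O(\N\fp^{-1/2}),
\]
where $\mathfrak P$ runs over primes of $E_i$.
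\end{enumerate}

We evaluate $g_i$ at a non-zero $S$-integer through the part of its ideal prime to $S$. All arithmetic functions vanish at $0$. A vector $x\in\fo_S^2$ is \emph{primitive} if it is primitive at every $v\notin S$.

Let $\mathfrak X$ be the finite set of $\chi=(\chi_i)\in\prod_i\Xi(K_i)$ with $\theta_i=\chi_i\circ N_{E_i/K_i}$ for all $i$. For $y\in k_v^2$ with $F_0(y)\ne0$, put $\chi_v(y)=\prod_i\chi_{i,v}(\ell_i(y))$, and let $\chi_S=\prod_{v\in S}\chi_v$.

For an Euler product $\Lambda=\prod_v\Lambda_v$, let $\Lambda^*$ be the leading Laurent coefficient at $s=1$ of $\prod_{v\notin S}\Lambda_v(s)$. We set
\[
\Lambda=\prod_i\frac{\zeta_{E_i}}{\zeta_{K_i}},\qquad J=\sum_i(b_i-1),\qquad\kappa=\prod_i\frac{n_i^{b_i-1}}{(b_i-1)!},
\]
and, for $v\notin S$,
\[
\sigma_v(\chi)=\Lambda_v(1)^{-1}\int_{y\in\fo_v^2\text{ primitive}}\bar\chi_v(y)\prod_ig_i(\ell_i(y))\,dy .
\]
Here $\ell_i(y)$ is read as an ideal supported above $v$.

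On $k_S^2=\prod_{v\in S}k_v^2$ we use the measure $dy=|\Delta_k|^{-1}\prod dy_v$ and the function
\[
\delta(y)=\min\big(\tfrac12,\min_{v\in S}|F_0(y_v)|_v\big).
\]
In the notation $x/X$, only the archimedean components are divided by $X$.

\begin{theorem}\label{corr}
Assume \textbf{NH}. Let $w$ be a continuous function on $\{y\in k_S^2:\delta(y)>0\}$ with bounded support, such that $w\ll|\log\delta|^{O(1)}$. Then, as $X\to\infty$,
\[
\sum_{\substack{x\in\fo_S^2\text{ primitive}\\F_0(x)\ne0}}w\Big(\frac xX\Big)\prod_ig_i(\ell_i(x))
=\Big(\kappa\Lambda^*\sum_{\chi\in\mathfrak X}\int_{k_S^2}w\bar\chi_S\,dy\prod_{v\notin S}\sigma_v(\chi)+o(1)\Big)X^{2d}(d\log X)^J.
\]
The products converge absolutely.
\end{theorem}

\section{Properties of the local densities}

Let $v\notin S$ and let $y\in\fo_v^2$ be primitive. There is at most one pair $(i,\fp)$ with $\fp\mid v$ and $\fp\mid\ell_i(y)$, and then $\fp$ has degree one over $v$. For a given pair of this kind, the set where $\ord_\fp\ell_i(y)=j\ge1$ has measure $q_v^{-j}(1-q_v^{-1})^2$. If $\chi\in\mathfrak X$, then $g_i\bar\chi_i(\fp)=a_i(\fp)+O(\N\fp^{-1/2})$, where $a_i(\fp)$ is the number of primes of $E_i$ of degree one over $\fp$. It follows that
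\begin{equation}\label{sigma}
\sigma_v(\chi)=1+O(q_v^{-3/2}).
\end{equation}

In this section and the next, $X$ is large and
\[
\cL=\log X,\qquad z=\exp(\cL^{1/10}),\qquad Z=\exp(\cL^{1/2}).
\]
The letter $c$ denotes a small positive constant, and $A$ an arbitrarily large one. We write $|\cdot|$ for the largest modulus of a conjugate. In a number field $K$, an ideal $\fd$ has $O(N^{[K:\Q]}/\N\fd)$ non-zero elements of size at most $N$.

We write $\E_x$ for $X^{-2d}$ times a sum over $x\in\fo^2$ with $|x|\ll X$ and $F_0(x)\ne0$. A set of such $x$ is \emph{negligible} if its density is $O_A(\cL^{-A})$ for all $A$. A \emph{cell} is the intersection of a box of size $O(X)$, in a fixed $\Z$-basis of $\fo^2$, with a residue class modulo a positive integer. An ideal is \emph{$y$-smooth} if its prime factors lie above rational primes $p\le y$. The divisor function is $\tau$, and $\tau_{>y}$ counts the divisors having no such prime factor.

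\begin{lemma}\label{div}
Let $z\le y\le X$ and let $C$ be fixed. Then
\[
\E_x\tau(F_0(x))^C\ll\cL^{O(1)},\qquad\E_x\tau_{>y}(F_0(x))^C\ll(\cL/\log y)^{O(1)}.
\]
If $u\ge1$ and $y^{u+d}\le X$, the set of $x$ for which the $y$-smooth part of $F_0(x)$ has norm exceeding $y^u$ has density $O(e^{-u}\cL^{O(1)})$.
\end{lemma}

\begin{proof}
Let $\varrho(\fd)$ be the density of the condition $\fd\mid F_0(x)$. It is multiplicative. Factoring $F_0$ into linear forms gives $\varrho(\fp^j)\ll\N\fp^{-\lceil j/\deg F_0\rceil}$. For $\N\fd\le X$ we have $\E_x1_{\fd\mid F_0(x)}\ll\varrho(\fd)$.

An ideal $\fa$ of norm $X^{O(1)}$ is a product of $O(1)$ primes and $O(1)$ ideals of norm at most $X$. Hence $\tau(\fa)^C\ll\sum_{\fd\mid\fa,\,\N\fd\le X}\tau(\fd)^{O(1)}$. The first two bounds now follow from Mertens' theorem.

For the last assertion, $F_0(x)$ has a $y$-smooth divisor with norm in $(y^u,y^{u+d}]$. So the density is
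\[
\ll e^{-u}\sum_{\fd\ y\text{-smooth}}\varrho(\fd)\N\fd^{1/\log y}\ll e^{-u}\cL^{O(1)}.\qedhere
\]
\end{proof}

All the functions that we average are $O((\cL\,\tau(F_0(x)))^{O(1)})$. By the Cauchy--Schwarz inequality, we may therefore ignore negligible sets.

\begin{lemma}\label{kub}
Let $z\le y\le X^{1/(\log\cL)^2}$. For each $v\notin S$ above a prime $p\le y$, let $\phi_v$ be a function on $\fo_v^2$. Suppose that, on the set where $\ord_vF_0=j$, it has period $\fp_v^{j+1}$, is $O((j+1)^{O(1)})$, and equals $1$ if $j=0$. Put $\Phi=\prod_v\phi_v$.

(a) We have $\Phi=\sum_\fd\Phi_\fd$, where $\fd$ is $y$-smooth and $\Phi_\fd\ll\tau(\fd)^{O(1)}$ has period $\N\fd^2$. If $u\ge1$ and $y^{u+d}\le X$, the sum of the terms with $\N\fd>y^u$ has mean square $O(e^{-u/2}\cL^{O(1)})$.

(b) If the modulus of a cell $\cB$ is an $S$-unit of size $\cL^{O(1)}$, then
\[
\sum_{x\in\cB,\ F_0(x)\neq0}\Phi(x)=\#\cB\prod_v\int_{\fo_v^2}\phi_v+O_A(X^{2d}\cL^{-A}).
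\]
\end{lemma}

\begin{proof}
Take $\Phi_\fd=\prod_{\fp_v^j\|\fd}(\phi_v-1)1_{\ord_vF_0=j}$. This vanishes unless $\fd\mid F_0(x)$, so (a) follows from Lemma \ref{div}.

For (b), take $y^u=X^{1/10}$. Splitting into residue classes evaluates the terms with $\N\fd\le y^u$, with total error $O(X^{2d-1/2})$. The resulting series is completed using the last estimate in the proof of Lemma \ref{div}. Finally, $e^{-u/4}\ll_A\cL^{-A}$.
\end{proof}

\section{Proof of Theorem \ref{corr}}

\subsection{Extraction of the small primes}

Call a prime \emph{small} if it lies above some $p\le z$, and \emph{large} otherwise. Factor each ideal as $\fa=\fa'\fa''$, where $\fa'$ contains the small primes. A subscript $z$ on an $L$-function means that the small Euler factors are removed. Put $u_0=\cL/\log z$.

Fix $i$, and drop it from $K_i,E_i,\theta_i,g_i$. For a unitary Hecke character $\eta$ of $K$, unramified at the large primes, \textbf{NH} gives
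\[
D(s,\eta):=\sum_{\fa=\fa''}\frac{g(\fa)\eta(\fa)}{\N\fa^s}=L_z(s,\theta\cdot\eta\circ N_{E/K})\,D_1(s,\eta).
\]
Here $D_1$ is holomorphic and bounded for $\Re s\ge3/4$, and $D_1(1,\eta)=1+O(z^{-1/4})$.

Consider the finitely many $\chi\in\Xi(K)$ such that $\theta=\chi\circ N_{E/K}$ on at least one factor of $E$. Let $\sum_{j\le b_i}c_j(s-1)^{-j}$ be the polar part of $D(s,\bar\chi)$, and let $r_z\asymp1/\log z$ be the residue of $\zeta_{K,z}$. Define
\[
P_\chi(T)=\frac1{r_z}\sum_j\frac{c_jT^{j-1}}{(j-1)!},\qquad g^\sharp(\fa)=g(\fa')\sum_\chi\chi(\fa'')P_\chi(\log\N\fa'').
\]
Thus $\sum_{\fa=\fa''}P_\chi(\log\N\fa)\N\fa^{-s}$ has the same polar part as $D(s,\bar\chi)$. Keeping only the leading terms, put
\[
g^\flat(\fa)=\gamma_i\,g(\fa')\sum_{\chi\circ N_{E/K}=\theta}\chi(\fa''),\qquad
\gamma_i=\frac{(n_id\cL)^{b_i-1}}{(b_i-1)!}\lim_{s\to1}(s-1)^{b_i-1}\frac{\zeta_{E,z}(s)}{\zeta_{K,z}(s)}.
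\]

By Mertens' theorem for Hecke characters, $D(s,\bar\chi)\ll1$ on the circle $|s-1|=1/\log z$. Hence $c_j\ll(\log z)^{-j}$. For $\log\N\fa\ll\cL$, each of $g,g^\sharp,g^\flat$ is therefore $O(\tilde g)$, where
\[
\tilde g(\fa)=|g(\fa')|\,\big(|g(\fa'')|+u_0^{b_i-1}\big).
\]
Moreover,
\begin{equation}\label{flat}
g^\sharp(\fa)-g^\flat(\fa)\ll\cL^{-1/2}\tilde g(\fa)\qquad\text{if }\log\N\fa''=n_id\cL+O(\cL^{1/2}).
\end{equation}

\begin{lemma}\label{major}
Let $\log N\asymp\cL$, and let $\mathcal C$ be a convex subset of $\{\xi\in K\otimes\R:|\xi|\le N\}$. Let $q\le Z$ be a $z$-smooth positive integer, and let $W$ be a function of the small part of $(\xi)$ with $|W|\le1$. Then, for every $\xi_0\in\fo_K$,
\[
\sum_{\xi\in\fo_K\cap\mathcal C,\ \xi\equiv\xi_0\bmod q}W(\xi)(g-g^\sharp)(\xi)\ll N^{[K:\Q]}\exp(-\cL^{1/3}).
\]
\end{lemma}

\begin{proof}
By Rankin's trick, the $\xi$ whose small part has norm exceeding $Z$ have density $O(\cL^{O(1)}\exp(-\cL^{2/5}))$. We discard them by Cauchy--Schwarz. Changing $1_{\mathcal C}$ on a set of density $O(1/Z)$, we may likewise replace it by a smooth function $\Psi$. We choose $\Psi$ to be supported where all conjugates have modulus between $N/Z$ and $2N$, with derivatives of order $j$ that are $O_j((Z/N)^j)$.

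Fix the small part $\fa'$. Let $\Phi$ be the function on id\`eles which is the product of $\Psi$ and the indicator of the finite id\`eles that generate $\fa'$ and are congruent to $\xi_0$ modulo $q$. It is invariant under the unit id\`eles congruent to $1$ modulo $q$. Let $\iota(\fa'')$ be an id\`ele generating $\fa''$, with component $1$ away from $\fa''$. Apart from the factor $W(\fa')g(\fa')$, our sum is
\[
\sum_{\fa''}(g-g^\sharp)(\fa'')\sum_{\xi\in K^*}\Phi(\xi\,\iota(\fa'')^{-1}).
\]
By Fourier inversion on $C_K$, this is a constant multiple of
\[
\sum_\eta\int_{(2)}\widehat\Phi(\eta,s)\Big(D(s,\eta)-\sum_\chi P_\chi\big(-\tfrac d{ds}\big)L_z(s,\chi\eta)\Big)ds.
\]
Here $\eta$ runs over the unitary characters that are trivial on $\R_{>0}$ and have conductor dividing $q$.

Let $\|\eta\|$ be the size of the archimedean parameters of $\eta$. There are $O((qR)^{O(1)})$ characters with $1+\|\eta\|\le R$. Integration by parts gives
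\[
\widehat\Phi(\eta,s)\ll_jZ^{O_j(1)}N^{[K:\Q]\Re s}(1+|s|+\|\eta\|)^{-j}.
\]
The expression in parentheses can have a pole only at $s=1$, and only when $\bar\eta$ is one of the characters $\chi$. In that case the polar parts cancel.

Move the contour to $\Re s=1-1/\log z$. Near this line the removed Euler factors are $O(\cL^{O(1)})$. So the convexity bound and Cauchy's estimate show that the parenthesis is $O((Z(1+|s|+\|\eta\|))^{O(1)})$. Summing over $\fa'$, we obtain $O(Z^{O(1)}N^{[K:\Q]}\exp(-c\cL^{9/10}))$, which suffices.
\end{proof}

We next choose sets $I_i$ of small primes.
\begin{itemize}
\item If $K_i=k$, then $I_i$ consists of the principal primes with $\cL^{1/20}<\log\N\fp\le\cL^{1/10}$.
\item If $K_r\neq k$, fix an integer $q_0\ge1$ with $q_0\fo_{K_r}\subset\ell_r(\fo^2)$. Then $I_r$ consists of the primes with $\cL^{1/80}<\log\N\fp\le\cL^{1/40}$ that have a generator congruent to $1$ modulo $q_0$.
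\end{itemize}
For each prime we fix one such generator, with all conjugates of comparable size. Let $\omega_i$ count the prime factors in $I_i$. Call $x$ \emph{typical} if $\omega_i(\ell_i(x))\ge2r$ for all $i$.

\begin{lemma}\label{upper}
Let $\Omega(x)=1_{x\text{ primitive}}\prod_i\tilde g_i(\ell_i(x))$. Then $\E_x\Omega(x)\ll_\eps\cL^{J+\eps}$. The $x$ that are not typical contribute $O(\cL^{J-c})$.
\end{lemma}

\begin{proof}
Expand the product, so that each $i$ contributes either $|g_i(\fa)|$ or $u_0^{b_i-1}|g_i(\fa')|$. Put $y=X^{1/(\log\cL)^2}$. Apart from the power of $u_0$, each term is $O(\Phi(x)\tau_{>y}(F_0(x))^{O(1)})$. Here $\Phi$ is the contribution of the places above primes $p\le y$, including primitivity at these places.

Apply H\"older's inequality, with exponent $1+\eps$ on $\Phi$. By Lemma \ref{div}, the other factor costs $(\log\cL)^{O_\eps(1)}$. By Lemma \ref{kub}(b) and the local measures given at the start of Section 3,
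\[
\E_x\Phi^{1+\eps}\ll\cL^{O(\eps)}\exp\Big(\sum_i\sum_\fp\frac{a_i(\fp)-1}{\N\fp}\Big).
\]
The inner sum extends up to $y$ or $z$, according to the choice made for $i$. Since $a_i(\fp)$ has mean $b_i$, the first assertion follows.

For the second, use $1_{\omega_i<2r}\le2^{2r-\omega_i}$. This lowers the exponent by at least $\frac12\sum_{\fp\in I_i}a_i(\fp)/\N\fp+O(1)$. By the Chebotarev theorem, this quantity is $\gg\log\cL$. Now take $\eps$ small.
\end{proof}

\subsection{Degree lowering}

In this subsection and the next, $m$ and $h$ are summation variables. Put $B(N)=\{m\in\fo:|m|\le N\}$. For a finitely supported function $f$ on $\fo$, let $\Delta_hf(m)=f(m)\overline{f(m+h)}$, and iterate this for $h\in\fo^s$. The Gowers norms are defined for $s\ge2$ by
\[
\|f\|_{s,N}^{2^s}=N^{-d(s+1)}\sum_{h\in\fo^s}\sum_m\Delta_hf(m).
\]
They are unchanged when $f$ is multiplied by an additive character. If $f$ is supported in $B(O(N))$, then $\|f\|_{s,N}^{2^s}\ll N^{-d}\sum|f|^{2^s}$.

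The dual group of $\fo$ is the quotient of $k\otimes\R$ by the inverse different. It is an $\fo$-module, and we write $\|\vartheta\|$ for the distance from $\vartheta$ to $0$. Put $e(\vartheta)=\exp(2\pi i\operatorname{Tr}\vartheta)$ and $\widehat f(\vartheta)=\sum_mf(m)e(\vartheta m)$.

\begin{lemma}\label{lower}
For each integer $t\ge0$ there is $C=C(k,t)$ with the following property. Let $0<\delta<\frac12$ and $\delta^{-C}\le P\le M^{1/C}$. Let $\alpha$ and $\beta$ be supported on $B(P)$ and $B(M)$, and put $f(x)=\sum_{am=x}\alpha(a)\beta(m)$. Suppose that $\alpha,\beta,f$ are bounded by $1/\delta$ and that $\|f\|_{t+2,PM}\ge\delta$.

(a) If $t\ge1$, then $\|\beta\|_{t+1,M}\ge\delta^C$.

(b) If $t=0$, there are $\vartheta$ and an integer $1\le q\le\delta^{-C}$ with $\|q\vartheta\|\le\delta^{-C}/M$ and $|\widehat\beta(\vartheta)|\ge\delta^CM^d$.
\end{lemma}

\begin{proof}
The symbols $\lesssim$ and $\gtrsim$ allow a loss of $\delta^{O(1)}$, and ``many'' means a proportion $\gtrsim1$. Put $N=PM$. Below, $\omega$ runs over $\{0,1\}^t$, and $\omega l=(\omega_il_i)_i$.

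\emph{Step 1: passing from $f$ to $\beta$.} We have $\sum_{h\in\fo^t}\int|\widehat{\Delta_hf}|^4\gtrsim N^{d(t+3)}$. By Parseval's identity there are frequencies $\phi(h)$, and coefficients $|c(h)|\le1$ supported on $B(2N)^t$, with $\sum_hc(h)\widehat{\Delta_hf}(\phi(h))\gtrsim N^{d(t+1)}$. Expanding one copy of $f$ gives
\[
\sum_{h,a,m}c(h)\alpha(a)\beta(m)e(\phi(h)am)\prod_{\omega\ne0}f_\omega(am+\omega\cdot h)\gtrsim N^{d(t+1)},
\]
where $f_\omega$ is $f$ or $\bar f$.

Replace $(h,m)$ by $(h-ay,\,m+y_1+\dots+y_t)$ and average over $y\in B(M)^t$. The factor indexed by $\omega$ is independent of $y_i$ whenever $\omega_i=1$. So one application of Cauchy--Schwarz for each $y_i$ removes all the $f_\omega$. Write $l$ for the difference of the two copies of $y$, translate $h$ and $m$ back, and sum over $m$. We find that
\begin{equation}\label{large}
|\widehat{\Delta_l\beta}(a\,\partial(a,h,l))|\gtrsim M^d,\qquad\text{where }\ \partial(a,h,l)=\sum_\omega(-1)^{|\omega|}\phi(h-a\,\omega l),
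\end{equation}
for many $(a,h,l)\in B(P)\times B(4N)^t\times B(2M)^t$. For $t=0$ this is immediate.

By the large sieve, for each $l$ a $1/M$-separated set of frequencies at which $\widehat{\Delta_l\beta}$ is this large has $\lesssim1$ elements. So for many $l$ there is $\vartheta=\vartheta(l)$ such that $|\widehat{\Delta_l\beta}(\vartheta)|\gtrsim M^d$ and
\begin{equation}\label{close}
\|a\,\partial(a,h,l)-\vartheta\|\le1/M
\end{equation}
for many $(a,h)$. Fix such an $l$.

\emph{Step 2: eliminating $\phi$.} Put $T=2^t$. Given $(a,h)$ and elements $x_\omega^0,x_\omega^1\in B(P)$, consider the $2^T$ points
\[
(a_\nu,h_\nu)=(a,h)+\sum_\omega x_\omega^{\nu_\omega}\,(1,\omega l),\qquad\nu\in\{0,1\}^T.
\]
By averaging and $T$ applications of Cauchy--Schwarz, all these points satisfy \eqref{close} for many choices of the parameters. The vector $h_\nu-a_\nu\omega l$ does not depend on $\nu_\omega$. Hence
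\[
\sum_\nu(-1)^{|\nu|}\partial(a_\nu,h_\nu,l)=0.
\]
Multiply this identity by $\prod_\nu a_\nu$ and use \eqref{close}. With $D=2^T-1$, we get
\begin{equation}\label{poly}
\|R\,\vartheta\|\ll P^D/M,\qquad R=\sum_\nu(-1)^{|\nu|}\prod_{\nu'\ne\nu}a_{\nu'}.
\end{equation}
Write $a_\nu=w_*+\sum_\omega\nu_\omega w_\omega$. Then $R$ is a fixed form of degree $D$ in $\mathbf w=(w_*,(w_\omega))$ with integer coefficients. It is non-zero, because $\sum_\nu(-1)^{|\nu|}/a_\nu$ has a pole along $w_*=0$. The bound \eqref{poly} holds for many $\mathbf w\in B(O(P))^{T+1}$.

\emph{Step 3: $\vartheta$ lies on a major arc.} Fix $\mathbf w_1\in\Z^{T+1}$ with $R(\mathbf w_1)\ne0$. Some line $\mathbf w+\lambda\mathbf w_1$, with $\lambda\in\Z$ and $\lambda\ll P$, contains $\gtrsim P$ solutions of \eqref{poly}. On this line, $R$ is a polynomial in $\lambda$ with leading coefficient $R(\mathbf w_1)$.

Choose $D+1$ solutions $\lambda_j$ in an interval of length $\lesssim1$. By Lagrange interpolation, the positive integer $q=|R(\mathbf w_1)\prod_{i<j}(\lambda_i-\lambda_j)|\lesssim1$ is a combination of the corresponding values of $R$, with integer coefficients $\lesssim1$. So $q\vartheta$ has a representative $\eps\in k\otimes\R$ with $|\eps|\lesssim P^D/M$.

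Next choose a solution $\lambda$ at distance $\gtrsim P$ from the roots of all conjugates of the polynomial. At this point every conjugate of $R$ has modulus $\gtrsim P^D$. Since $|R\eps|\lesssim P^{2D}/M$ is very small, we have $|R\eps|=\|qR\vartheta\|\lesssim P^D/M$. Therefore $\|q\vartheta\|\lesssim1/M$. This proves (b).

\emph{Step 4: conclusion.} Let $t\ge1$. By Step 3, for any fixed $C'$ the frequencies $\vartheta(l)$ lie in $\lesssim1$ balls of radius $\delta^{C'}/M$. So a single $\vartheta$ satisfies $|\widehat{\Delta_l\beta}(\vartheta)|\gtrsim M^d$ for many $l$. For each $l_0\in\fo$, the sum $\sum_{l,m}\Delta_l\Delta_{l_0}\beta(m)$ is non-negative. Hence
\[
M^{d(t+2)}\lesssim\sum_l|\widehat{\Delta_l\beta}(\vartheta)|^2\le\sum_{l_0}\sum_{l,m}\Delta_l\Delta_{l_0}\beta(m),
\]
which gives (a).
\end{proof}

We use the following form of Ramar\'e's identity. Let $W$ be a function on $\Z_{\ge0}$ with $W(0)=0$, and put $W'(j)=W(j+1)/(j+1)$. If $\xi\in\fo_{K_i}$ is not divisible by the square of a prime of $I_i$, then
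\begin{equation}\label{ramare}
g_i(\xi)W(\omega_i(\xi))=\sum_{am=\xi}g_i(a)\,g_i(m)W'(\omega_i(m)).
\end{equation}
Here $a$ runs over the chosen generators of the primes of $I_i$. These primes are small, so the identity also holds with $g_i^\sharp(\xi)$ and $g_i^\sharp(m)$ in place of $g_i(\xi)$ and $g_i(m)$.

\begin{lemma}\label{unif}
Let $K_i=k$ and $j\ge1$. Suppose that $|W|\le1$ and that $W$ vanishes on $[0,j)$. Put $f_W=(g_i-g_i^\sharp)W(\omega_i)$. If $\Psi$ is a fixed smooth compactly supported function on $k\otimes\R$, and $\log N=\cL+O(\log z)$, then
\[
\|f_W\Psi(\cdot/N)\|_{j+1,N}\ll\exp(-c_j\cL^{1/20})
\]
for some $c_j>0$.
\end{lemma}

\begin{proof}
We use induction on $j$, and apply \eqref{ramare}. The exceptions to that identity have density $O(\exp(-\cL^{1/20}))$, so they are harmless. Split the sum into $O(\cL)$ ranges $P/2<|a|\le P$. The conjugates of $a$ have comparable size, so we may insert a smooth cutoff $\Psi'(mP/N)$ with $\Psi'$ fixed. We then remove $\Psi(\cdot/N)$ by Fourier inversion.

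It remains to bound the norm of $f(x)=\sum_{am=x}\alpha(a)\beta(m)$. Here $\alpha$ is bounded and supported on pairwise non-associate primes, and $\beta=f_{W'}\Psi'(\cdot\,P/N)$.

Let $\delta=\exp(-\eps\cL^{1/20})$ with $\eps$ small, and suppose that this norm exceeds a large multiple of $\delta$. Every moment of $\beta$ is $O(\cL^{O(1)})$, and each $x\ne0$ has $O(\cL)$ divisors $a$. So deleting the values of $\beta$ larger than $\delta^{-1/2}$ changes $\beta$ and $f$ by $O_A(\delta^A)$ in each normalised $L^p$ norm with $p<\infty$. After this deletion, Lemma \ref{lower} applies with $t=j-1$ and $M\asymp N/P$.

If $j\ge2$ and $\eps$ is small enough, conclusion (a) contradicts the induction hypothesis for $W'$. If $j=1$, then $q\le z$ in conclusion (b). Split $\widehat\beta(\vartheta)$ into classes modulo $q$ and into $\delta^{-O(1)}$ boxes, so that $\Psi'(mP/N)e(\vartheta m)$ varies by $O(\delta^{2C})$ on each piece. Lemma \ref{major} then contradicts (b).
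\end{proof}

\subsection{Treatment of the linear factors}

\begin{lemma}\label{linear}
For each $i$ with $K_i=k$, let $f_i$ be $1_{\omega_i\ge2r}$ times one of $g_i$, $g_i^\sharp$, $g_i-g_i^\sharp$. Suppose that the last choice is made at least once. If $K_r\neq k$, let $f_r=1_{\omega_r\ge2r}\,g_r$. Then, for every cell $\cB$ of modulus $\cL^{O(1)}$,
\[
\sum_{x\in\cB}\prod_if_i(\ell_i(x))\ll_AX^{2d}\cL^{-A}.
\]
\end{lemma}

\begin{proof}
We recall the generalised von Neumann inequality. Let $\lambda_1,\dots,\lambda_R$, with $R\ge2$, be binary linear forms over a finite commutative ring whose pairwise determinants are units. With the usual normalisations,
\begin{equation}\label{gvn}
\Big|\E_m\prod_{j\le R}\phi_j(\lambda_j(m))\Big|\le\|\phi_1\|_{U^{R-1}}\prod_{j\ge2}\|\phi_j\|_{L^{2^{R-2}}}.
\end{equation}
This is clear for $R=2$. The general case follows by induction, using Cauchy--Schwarz along $\ker\lambda_R$ and then H\"older's inequality.

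Suppose first that $K_r\ne k$. A chosen generator $a$ is congruent to $1$ modulo $q_0$. So there is $A_a\in M_2(\fo)$ with $\ell_r(A_am)=a\ell_r(m)$, and $a\mid\ell_r(x)$ if and only if $x\in A_a\fo^2$.

Put $\Phi(x)=1_\cB(x)\prod_{i<r}f_i(\ell_i(x))$. Apply \eqref{ramare} to $f_r$; the exceptions form a negligible set. By Cauchy--Schwarz, the square of the contribution of $P/2<|a|\le P$ is
\begin{equation}\label{cs}
\ll(X/P)^{2d}\cL^{O(1)}\sum_{a,a'}\Big|\sum_{m\in\fo^2}\Phi(A_am)\overline{\Phi(A_{a'}m)}\Big|.
\end{equation}
Here $\exp(\cL^{1/80})\ll P^{2d}\ll\exp(\cL^{1/40})$.

Two of the forms $\ell_i\circ A_a$ and $\ell_j\circ A_{a'}$, with $i,j<r$, can be proportional only if $a/a'$ lies in one of $O(1)$ fixed cosets of $k^*$ in $K_r^*$. Given one of $a,a'$, this leaves $O(P^d)$ choices for the other. Also $\sum_{a,m}|\Phi(A_am)|^2\ll X^{2d}\cL^{O(1)}$. So these pairs contribute $O(X^{4d}P^{-d}\cL^{O(1)})$ to \eqref{cs}.

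For any other pair, the pairwise determinants of the $2r-2$ forms are non-zero and have norm $P^{O(1)}$. Choose a rational prime $p\asymp X$ exceeding a large multiple of $X$. The determinants are then units in $\fo/p$. We cut off each $f_i$ by a smooth function $\Psi(\cdot/X)$ equal to $1$ on $\ell_i(\cB)$, and regard the inner sum as a sum over $(\fo/p)^2$.

There are three conditions on $m$: it lies in a box of size $O(X/P)$, and $A_am$ and $A_{a'}m$ lie in $\cB$. Modulo $p$, each defines a linear image of a product of $2d$ arithmetic progressions. So each has a Fourier expansion of total mass $O(\cL^{2d})$. The resulting characters can be absorbed into two of the functions.

Now use \eqref{gvn}, the monotonicity of the Gowers norms, and Lemma \ref{unif} with $j=2r$. They bound the inner sum by $O(X^{2d}\exp(-c\cL^{1/20}))$. Hence \eqref{cs} is $O(X^{4d}\exp(-c\cL^{1/80}))$, as required.

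If all the $K_i$ equal $k$, apply \eqref{gvn} modulo $p$ directly to the original sum. In this case we adjoin two further linear forms to absorb the characters.
\end{proof}

\subsection{Treatment of the quadratic factor and end of the proof}

Let $\cB$ be a cell whose modulus is an $S$-unit at most $\cL$. Omitting the zeros of $F_0$ from both sides, we claim that
\begin{equation}\label{cell}
\sum_{x\in\cB\text{ primitive}}\prod_ig_i(\ell_i(x))=\kappa\Lambda^*(d\cL)^J\sum_{\chi\in\mathfrak X}\prod_{v\notin S}\sigma_v(\chi)\sum_{x\in\cB}\bar\chi_S(x)+O(X^{2d}\cL^{J-c}).
\end{equation}

By Lemma \ref{upper} we may restrict to typical $x$. Outside a set of density $O(\cL^{-A})$, primitivity is detected by $\sum\mu(\fd)$, taken over the $\fd\mid x$ prime to $S$ with $\N\fd\le\cL^A$. So Lemma \ref{linear} lets us replace $g_i$ by $g_i^\sharp$ for each linear factor in turn. We then restore the $x$ that are not typical, again by Lemma \ref{upper}.

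By Lemma \ref{div}, the condition in \eqref{flat} holds outside a negligible set. So \eqref{flat} and Lemma \ref{upper} let us replace these $g_i^\sharp$ by $g_i^\flat$. At negligible cost, we now impose primitivity only at the small primes.

A local character of finite order is trivial near $1$. We can therefore cut $\cB$ into $\cL^{O_A(1)}$ cells with $S$-unit moduli, so that each relevant function $\chi_{i,S}(\ell_i(x))$ is constant on each cell, apart from cells of total density $O(\cL^{-A})$. For $\fa=(\ell_i(x))$, the product formula gives
\[
\chi_i(\fa'')=\bar\chi_{i,S}(\ell_i(x))\prod_{v\notin S\text{ small}}\bar\chi_{i,v}(\ell_i(x)).
\]
Hence, on each good cell, any product of the $g_i^\flat(\ell_i(x))$ with the primitivity condition is a linear combination of $O(1)$ functions $\Phi$ as in Lemma \ref{kub}, with $y=z$.

If $K_r\ne k$, apply Lemma \ref{kub}(a) with $u=\cL^{1/10}$. Up to an error $O_A(X^{2d}\cL^{-A})$, the sum of $\Phi(x)(g_r-g_r^\sharp)(\ell_r(x))$ over a cell splits into $\exp(O(\cL^{1/5}))$ sums covered by Lemma \ref{major}. So we may replace $g_r$ by $g_r^\sharp$, and then by $g_r^\flat$ as before.

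All the factors are now $g_i^\flat$, and Lemma \ref{kub}(b) evaluates the sum. The claim \eqref{cell} follows from \eqref{sigma} and the identity
\[
\prod_i\gamma_i=\kappa\Lambda^*(d\cL)^J\prod_{v\notin S\text{ small}}\Lambda_v(1)^{-1}.
\]

It remains to insert the weight. Both sides of Theorem \ref{corr} are unchanged when $w$ is dilated by an $S$-unit, so we may assume that only $x\in\fo^2$ occur. If $w$ has compact support in $\{\delta>0\}$, the theorem follows from \eqref{cell} by approximation with step functions. The error in this approximation is controlled by \eqref{cell} for majorants $g_i^+\ge|g_i|$ satisfying \textbf{NH} with $\theta_i=1$.

For general $w$, note that the $x$ with $\delta(x/X)<\eps$ are covered by $\eps^{-O(1)}$ cells of total density $O(\eps^{c'})$, for some $c'>0$. By \eqref{cell}, there is $c''>0$ such that their mass for the weight $\prod_i g_i^+$ is $O(\eps^{c'}X^{2d}\cL^J)$ whenever $\eps\ge\cL^{-c''}$. Summing dyadically, the range $\cL^{-c''}\le\delta<\eps$ contributes $O(\eps^{c'/2}X^{2d}\cL^J)$ to the weighted sum.

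In the range $\cL^{-A}\le\delta<\cL^{-c''}$ we have $w\ll(\log\cL)^{O(1)}$, so the contribution is $o(X^{2d}\cL^J)$. For $\delta<\cL^{-A}$ the same bound follows from Cauchy--Schwarz, since $w(x/X)\ll\cL^{O(1)}$ whenever $F_0(x)\ne0$. Letting $\eps\to0$ completes the proof of Theorem \ref{corr}.\qed

\section{Proof of Theorem \ref{main}}

\subsection{Reformulation of the counting problem}

Write $F=c_F\prod_{i\le r}N_{K_i/k}(\ell_i)^{e_i}$, with $K_i$ and $\ell_i$ as in \textbf{NH}. Let $T\subset G$ be the norm one torus, $\widehat T$ its character group, and $\omega_T$ an invariant volume form on $T$. This torus is anisotropic. Let $D$ be the Cartier divisor on $V$ defined by $h$, with canonical section $s_D$.

Near a zero of $F$ of multiplicity $e$, the variety $V_{\bar k}$ is \'etale locally the base change of $Y$ by $t=u^e$. By (A1) the fibre $t=0$ of $Y$ is reduced, so this base change is normal. It is the toric variety with the same fan and with cocharacter lattice $\{(\nu,j):\deg\nu=ej\}$. Its reduced boundary is the Cartier divisor $D+\operatorname{div}u$, which corresponds to the function $h(\nu)+j$. Away from the zeros of $F$, the variety is \'etale locally the product of a curve with a fibre of $Y$.

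It follows that $V$ is Gorenstein with canonical singularities. The form $u^{-1}du\wedge\omega_T$ has simple poles along the toric boundary, so
\begin{equation}\label{can}
\omega_V^{-1}\cong\mathcal O(D)\otimes\pi^*\mathcal O(2).
\end{equation}

By (A1), $\|\nu\|\ll h(\nu)+\deg\nu$. Hence the $\Gamma$-sets
\[
\cA_0=\{\nu\in\Z^n:\deg\nu=0,\ h(\nu)=1\},\qquad\cA_i=\{\nu\in\Z^n:\deg\nu=e_i,\ h(\nu)=0\}
\]
are finite. They are also non-empty. Let $E_0$ be the \'etale $k$-algebra corresponding to $\cA_0$. For $i\ge1$, let $E_i$ be the \'etale $K_i$-algebra corresponding to $\cA_i$. Let $b_i$ be the number of factors of $E_i$, and define $J,\kappa,\Lambda$ from $E_1,\dots,E_r$ as in Section 2.

The inclusions $\cA_i\subset\Z^n$ define homomorphisms $R_{E_i/k}\Gm\to G$. For a Hecke character $\psi$ of $L$, let $\psi_i$ be its pull-back to $E_i$. At an unramified place $v$ with uniformiser $\varpi$, a prime of $E_i$ of degree one over $v$ determines a Frobenius-fixed $\nu\in\cA_i$. At this prime, $\psi_i$ takes the value $\psi_v(\nu(\varpi))$.

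Put $C^1=\ker(N_{L/k}:C_L\to C_k)$, a compact group. The character $\psi_0$ depends only on $\psi|_{C^1}$. Let $\mathfrak B$ be the group of characters of $C^1$ with $\psi_0=1$.

\begin{lemma}\label{finite}
The group $\mathfrak B$ is finite. Each of its elements extends to an element of $\Xi(L)$, uniquely up to $\Xi(k)\circ N_{L/k}$.
\end{lemma}

\begin{proof}
The permutation module of an \'etale algebra $E$ has $H^1=H^3=0$ and $H^2=\Xi(E)$. By Tate--Nakayama duality \cite[\S I.4]{Mi}, the finite order characters of $C^1$ form the group $H^2(k,\widehat T)=\Xi(L)/\Xi(k)\circ N_{L/k}$.

By (A2), the map $R_{E_0/k}\Gm\to T$ is surjective, so it has a section up to isogeny. Thus $\mathfrak B$ is a torsion group, and it equals the kernel of $H^2(k,\widehat T)\to H^2(k,\Z^{\cA_0})$. This kernel is $H^1(k,\Z^{\cA_0}/\widehat T)$. It is finite because $\Z^{\cA_0}/\widehat T$ is torsion-free, again by (A2).
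\end{proof}

We fix such extensions, and regard $\mathfrak B$ as a subset of $\Xi(L)$.

The ratio of two anticanonical heights extends to a positive continuous function on the compact space $V(\Ad)$. So it suffices to prove the theorem, for all $\varphi$, for one height \cite[\S3]{Pe}. Using \eqref{can}, we take $H=H_D\cdot H(x)^2$. Here $H(x)=\prod_v\|x\|_v$ is the usual height on $\PP^1$, and $H_D=\prod_vH_v$ with $H_v=\|s_D\|_v^{-1}$. The metric on $\mathcal O(D)$ is taken to be smooth at the infinite places and locally constant at the finite ones. On a singular variety, smoothness is understood through local embeddings.

By the Stone--Weierstrass theorem, we may assume that $\varphi=\prod_{v\in S}\varphi_v$, with each $\varphi_v\ge0$ smooth or locally constant. We put $\varphi_v=1$ for $v\notin S$. We enlarge $S$ so that $\fo_S$ is principal and condition (3) of \textbf{NH} holds. We also require that, outside $S$, the field $L$ and the characters in $\mathfrak B$ are unramified, $c_F$ is a unit, $\omega_T$ has good reduction, $q_v$ is large, and $H_v$ comes from the toric model.

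\subsection{Counting in a fibre}

Let $x\in\fo_S^2$ be primitive with $F(x)\ne0$, and let $U_x$ be the $T$-torsor $N_{L/k}(\xi)=F(x)$. Put $d\mu_v=|\omega_T|_v$ for $v\in S$. For $v\notin S$ put $d\mu_v=L_v(1,\widehat T)|\omega_T|_v$, so that $T(\fo_v)$ has mass $1$. Define
\[
Z_v(x;s,\psi)=\int_{U_x(k_v)}\varphi_vH_v^{-s}\psi_v\,d\mu_v,\qquad
c_T^{-1}=\#H^1(k,\widehat T)\,|\Delta_k|^{(n-1)/2}L(\cdot,\widehat T)^*,
\]
and
\begin{equation}\label{cx}
c(x)=c_T\,\zeta_{E_0}^*\sum_{\psi\in\mathfrak B}\prod_{v\in S}Z_v(x;1,\psi)\prod_{v\notin S}\frac{Z_v(x;1,\psi)}{\zeta_{E_0,v}(1)}.
\end{equation}
For a large constant $C$, define multiplicative functions away from $S$ by $g_i^+(\fp)=a_i(\fp)+C\N\fp^{-1/2}$ and $g_i^+(\fp^j)=C(j+1)^n$ for $j\ge2$. Put
\[
c^+(x)=\prod_{v\in S}\Big(1+\Big|\log\frac{|F(x)|_v}{\|x\|_v^{nm}}\Big|\Big)^{n}\prod_ig_i^+(\ell_i(x)).
\]

\begin{lemma}\label{fibre}
Let $W\in C_c^\infty(0,\infty)$. Uniformly in $x$ and in $R\gg1$,
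\[
\sum_{P\in U_x(k)}\varphi(P)W\Big(\frac{H_D(P)}R\Big)=c(x)\frac{R(\log R)^{b_0-1}}{(b_0-1)!}\int W+O\big(c^+(x)R(\log(2+R))^{b_0-2}\big).
\]
Moreover $c(x)\ll c^+(x)$, and the sum is empty if $R$ is small enough.
\end{lemma}

\begin{proof}
The last assertion holds because $H_D\gg1$ on $U(k)$.

Taking id\`ele classes maps $U_x(\Ad)$ to $C^1$. The non-empty fibres of this map are $T(k)$-orbits, and the fibre over $1$ is $U_x(k)$. The subgroup $T(\Ad)/T(k)$ is open in $C^1$, and its index is the order of the Tate--Shafarevich group of $T$. By Ono's formula \cite{On}, this order times the Tamagawa number of $T$ is $\#H^1(k,\widehat T)$. This is therefore the Tamagawa volume of $C^1$. Fourier inversion on $C^1$ gives, for $\Re s$ large,
\begin{equation}\label{poisson}
\sum_{P\in U_x(k)}\varphi(P)H_D(P)^{-s}=c_T\sum_\psi\prod_vZ_v(x;s,\psi).
\end{equation}
Here $\psi$ runs over the characters of $C^1$, each extended to a unitary character of $C_L$. The convergence needed for \eqref{poisson} follows from the estimates below, in which $\Re s\ge3/4$ is bounded.

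\emph{Places in $S$.} The torus $T$ acts on $(V,\mathcal O(D))$ and fixes $s_D$, and each $V(k_v)$ is compact. So $\varphi H_D^{-s}$ is invariant under a compact open subgroup of the finite ad\`elic points of $T$ which does not depend on $x$. Only characters trivial on this subgroup contribute. Their number grows polynomially with the size $\|\psi\|$ of their archimedean parameters. For the same reason, at an infinite place the derivatives of order $j$ of $\varphi_vH_v^{-s}$ along $T$ are $O_j((1+|s|)^jH_v^{-\Re s})$.

Each coordinate $\xi_j$ of $G_{\bar k}$ gives regular sections $\xi_j^{\pm1}t^Cs_D^C$ on $Y_{\bar k}$, for $C$ large. So if $\|x\|_v\asymp1$, then $|\xi_j|_v^{\pm1}\ll(H_v/|F(x)|_v)^C$. For $Q\geq2$, the subset of $U_x(k_v)$ where $H_v\le Q$ therefore has measure $O((\log Q+|\log|F(x)|_v|)^{n-1})$. Integrating by parts, we obtain for every $j$
\[
\prod_{v\in S}Z_v(x;s,\psi)\ll_j\frac{(1+|s|)^{O_j(1)}}{(1+\|\psi\|)^j}\prod_{v\in S}\Big(1+\Big|\log\frac{|F(x)|_v}{\|x\|_v^{nm}}\Big|\Big)^{n}.
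\]
By dominated convergence, $Z_v(\cdot\,;1,\psi)$ is continuous where $F\ne0$.

\emph{Places outside $S$.} The norm is surjective on units. So the $T(\fo_v)$-orbits in $U_x(k_v)$ are indexed by the Frobenius-fixed $\nu\in\Z^n$ with $\deg\nu=\ord_vF(x)$. On the orbit indexed by $\nu$ we have $H_v=q_v^{h(\nu)}$. If $\xi_\nu$ lies in that orbit, then
\begin{equation}\label{local}
Z_v(x;s,\psi)=\sum_\nu\psi_v(\xi_\nu)\,q_v^{-sh(\nu)}.
\end{equation}
If $v\nmid F(x)$, this is $L_v(s,\psi_0)(1+O(q_v^{-3/2}))$, up to a constant of modulus $1$ which equals $1$ when $\psi_v$ is unramified. Otherwise $\fp^j\|\ell_i(x)$ for a unique pair $(i,\fp)$ above $v$, and $|Z_v/L_v(s,\psi_0)|\le g_i^+(\fp^j)$.

\emph{Conclusion.} The term of \eqref{poisson} indexed by $\psi$ is thus $\prod_{v\notin S}L_v(s,\psi_0)$ times a holomorphic function which is $O_j(c^+(x)(1+|s|)^{O_j(1)}(1+\|\psi\|)^{-j})$.

Since $T$ is anisotropic, $\psi_0$ is trivial on the id\`eles of $k$ in each factor of $E_0$. So the only possible pole is at $s=1$. The $L$-function has a pole of order $b_0$ there if $\psi\in\mathfrak B$, and of smaller order otherwise.

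Apply Mellin inversion to $W$ and move the contour to $\Re s=3/4$, using the convexity bound. The leading terms of the residues for $\psi\in\mathfrak B$ give the main term. The other terms and the remaining integral fall within the stated error.
\end{proof}

\subsection{Summation over the base}

On $U(k_v)$, the local Tamagawa measure of our metric is
\[
d\tau_v=H_v^{-1}|\omega_T|_v\,d\tau_v^1,\qquad\text{where }\ d\tau_v^1=\|x\|_v^{-2}|u\,dv-v\,du|_v.
\]
Put $\Lambda_V=\zeta_k\,\Lambda\,\zeta_{E_0}/L(\cdot,\widehat T)$. Let $\mathcal P$ be the finite set of $(\psi,\chi)\in\mathfrak B\times\prod_i\Xi(K_i)$ such that
\begin{equation}\label{conds}
\psi_i=\chi_i\circ N_{E_i/K_i}\quad(1\le i\le r),\qquad\psi^m|_{C_k}=\prod_i\chi_i|_{C_k}.
\end{equation}
By the last condition, $\psi_v(\xi)\bar\chi_v(x)$ is a function on $U(k_v)$. Define
\[
I=\frac{\Lambda_V^*\,|\Delta_k|^{-n/2}}{\#H^1(k,\widehat T)}\sum_{(\psi,\chi)\in\mathcal P}\ \prod_{v\in S}\int_{U(k_v)}\varphi_v\psi_v\bar\chi_v\,d\tau_v\prod_{v\notin S}\frac1{\Lambda_{V,v}(1)}\int_{U(k_v)}\psi_v\bar\chi_v\,d\tau_v.
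\]

\begin{theorem}\label{count}
As $B\to\infty$,
\[
\sum_{P\in U(k),\ H(P)\le B}\varphi(P)=(c_0+o(1))B(\log B)^{J+b_0},\qquad c_0=\frac{\kappa\,J!\,I}{2^{J+1}(J+b_0)!}.
\]
\end{theorem}

\begin{proof}
We first sum $c(x)$ over the points of $\PP^1(k)$ with $F(x)\ne0$. These are primitive vectors modulo $\fo_S^*$. Let $W\in C_c^\infty(0,\infty)$. By the unit theorem, there is a continuous compactly supported function $w_0$ on $\prod_{v\in S}(k_v^2\smallsetminus0)$ with
\[
\sum_{\epsilon\in\fo_S^*}w_0(\epsilon y)=W\Big(\prod_{v\in S}\|y_v\|_v^2\Big).
\]
With $R=X^{2d}$, the sum of $c(x)W(H(x)^2/R)$ over $\PP^1(k)$ equals the sum of $c(x)w_0(x/X)$ over primitive vectors.

Fix $\psi\in\mathfrak B$. For $v\notin S$, the value of \eqref{local} at $s=1$ depends only on $j=\ord_vF(x)$. Call it $Z_v[j]$. We have $Z_v[0]=1+O(1/q_v)$. For $\fp$ of degree one over $v$, put $g_i(\fp^j)=Z_v[e_ij]/Z_v[0]$. The other primes never divide $\ell_i(x)$, so we may define $g_i$ there in any way consistent with \textbf{NH}. By \eqref{local}, \textbf{NH} then holds with $\theta_i=\psi_i$.

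For $\lambda\in k_v^*$ we have $Z_v(\lambda y;1,\psi)=\psi_v(\lambda)^mZ_v(y;1,\psi)$. In particular, the archimedean factors are invariant under positive real scalars. So Theorem \ref{corr} applies to the term of \eqref{cx} indexed by $\psi$, with $w=w_0\prod_{v\in S}Z_v(\cdot\,;1,\psi)$.

To compute $\int w\bar\chi_S$, integrate first along the orbits of $k_S^*$. Put $\eta=\psi^m\prod_i\bar\chi_i$, restricted to $C_k$. Unfolding the sum over $\fo_S^*$ produces an integral of $\eta$ over $k_S^*/\fo_S^*$ against a function of $|\lambda|$. The character $\eta$ has finite order and is unramified outside $S$, and $\fo_S$ is principal. So this integral vanishes unless $\eta=1$.

When $\eta=1$, the class number formula gives
\[
\int_{k_S^*/\fo_S^*}W(|\lambda|^2)|\lambda|^2\prod_{v\in S}\frac{d\lambda_v}{|\lambda_v|_v}=\tfrac12|\Delta_k|^{1/2}\zeta_k^*\int W,
\]
and the measure left on $\prod_{v\in S}\PP^1(k_v)$ is $|\Delta_k|^{-1}\prod_v\tau_v^1$. For $v\notin S$, Haar measure on primitive vectors pushes forward to $(1-1/q_v)\tau_v^1$. Collecting the factors, we get
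\[
\sum_{x\in\PP^1(k)}c(x)W\Big(\frac{H(x)^2}R\Big)=\Big(\frac{\kappa I}{2^{J+1}}\int W+o(1)\Big)R(\log R)^J.
\]
The same argument gives $\sum_{H(x)^2\le R}c^+(x)\ll R(\log R)^J$ for $R\ge2$. By Lemma \ref{fibre} we have $c(x)\ge0$, so $W$ may be replaced by $1_{(0,1]}$ in the last display.

Now sum Lemma \ref{fibre} over $x$, with $R=B/H(x)^2$. By partial summation, the errors total $O(B(\log B)^{J+b_0-1}\log\log B)$. The main terms give
\[
\Big(\frac{\kappa I}{2^{J+1}}\int W+o(1)\Big)B\int_0^{\log B}\frac{\rho^J(\log B-\rho)^{b_0-1}}{(b_0-1)!}\,d\rho .
\]
The integral over $\rho$ equals $J!\,(\log B)^{J+b_0}/(J+b_0)!$. Since $\varphi\ge0$, we may again pass from $W$ to a sharp cutoff.
\end{proof}

\section{Peyre's constant}

It remains to show that $b=J+b_0+1$ and that $c_0$ is the constant in Theorem \ref{main}.

\subsection{The factors $\alpha$ and $\beta$}

Let $\mathcal R_i$ be the set of zeros of $N_{K_i/k}(\ell_i)$ in $\PP^1(\bar k)$, and let $\mathcal R$ be the union of these sets. Put
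\[
\cA=\cA_0\sqcup\bigsqcup_i(\mathcal R_i\times\cA_i),\qquad M=\bar k[U]^*/\bar k^*.
\]

\begin{lemma}\label{pic}
The components of $(V^\circ\smallsetminus U)_{\bar k}$ are indexed by $\cA$, and there is an exact sequence of torsion-free $\Gamma$-modules
\begin{equation}\label{seq}
0\to M\to\Z^\cA\to\Pic V^\circ_{\bar k}\to0.
\end{equation}
These components generate the effective cone. Moreover, $\Br V^\circ_{\bar k}=0$.
\end{lemma}

\begin{proof}
We use the toric charts of Section 5.1. The toric valuation $(\nu,j)$ has log discrepancy $h(\nu)+j$. This equals $1$ exactly for the elements of $\cA$. An exceptional divisor that is not toric has log discrepancy at least $1$ for the toric pair. It also lies above the boundary, which is Cartier, so its discrepancy over $V$ is positive. Every divisor of discrepancy zero appears on every resolution. This proves the first assertion.

The variety $U_{\bar k}\cong(\PP^1\smallsetminus\mathcal R)\times\Gm^{n-1}$ has trivial Picard group. The variety $V^\circ$ contains the smooth locus of the normal projective variety $V$, so it has no non-constant units. This gives \eqref{seq}.

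There is an exact sequence $0\to M_0\to M\to\widehat T\to0$, where $M_0$ is the group of divisors of degree zero supported on $\mathcal R$. Suppose that an element of $M$ is divisible by a prime $p$ in $\Z^\cA$. By (A2), its image in $\widehat T$ is divisible by $p$, so we may assume that it lies in $M_0$. The vertical components have multiplicity one in their fibres, so it is divisible by $p$ in $M_0$. Thus the Picard group is torsion-free.

The valuations in $\cA$ are $T$-invariant. So a non-zero space of sections of a divisor supported on the boundary contains a $T$-eigenvector, which is a monomial in $\xi$ times a function of $x$. Hence every effective divisor is equivalent to a non-negative combination of boundary components and fibres. Each fibre is itself equivalent to a sum of boundary components.

Finally, by (A2), $V^\circ_{\bar k}$ has an open subset isomorphic to $(\PP^1\smallsetminus\mathcal R)\times\A^{n-1}$. Its Brauer group vanishes by Tsen's theorem.
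\end{proof}

Since $\widehat T^\Gamma=0$, the group $M^\Gamma=M_0^\Gamma$ has rank $r-1$. So \eqref{seq} gives
\begin{equation}\label{rank}
b=b_0+J+1,\qquad L(s,\Pic V^\circ_{\bar k})=\Lambda_V(s).
\end{equation}
Let $\Xi_0$ be the kernel of the map
\[
\iota:\Xi(k)\to\Xi(L)\times\prod_i\Xi(K_i),\qquad\eta\mapsto\big(\eta\circ N_{L/k},(\eta^{e_i}\circ N_{K_i/k})_i\big).
\]
It is a subgroup of the finite group $H^1(k,\widehat T)=\ker(\Xi(k)\to\Xi(L))$.

\begin{lemma}\label{ab}
(a) We have $\displaystyle\alpha=\frac{\kappa\,J!}{2^{J+1}(b-1)!\,\#\Xi_0}$.

(b) The rule
\[
(\psi,\chi)\mapsto\operatorname{cores}_{L/k}(\xi,\psi)-\sum_i\operatorname{cores}_{K_i/k}(\ell_i(x),\chi_i)
\]
defines a surjection $\mathcal P\to\Br V^\circ/\Br k$. Each of its fibres has $\#H^1(k,\widehat T)/\#\Xi_0$ elements.
\end{lemma}

\begin{proof}
Let $Q$ be the group generated by the coordinates $\xi_j$ and the linear factors of $F$ over $\bar k$, modulo constants. It is the quotient of the permutation module $\Z^n\oplus\Z^{\mathcal R}$ by the single relation $N_{L/k}(\xi)=F(x)$. Hence
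\[
H^1(k,Q)=\Xi_0,\qquad H^2(k,Q)=\operatorname{coker}\iota,
\]
where $(\psi,\chi)$ stands for the class with components $\psi$ and $\bar\chi_i$.

Give each $\xi_j$ weight $m$ and each linear factor weight $1$. This yields an exact sequence $0\to M\to Q\to\Z\to0$. The image of $Q^\Gamma$ in $\Z$ is generated by $g=\gcd(n_1,\dots,n_r)$, because $nm=\sum n_ie_i$. Therefore $\#H^1(k,M)=g\,\#\Xi_0$. Also, $H^2(k,M)$ is the subgroup of $\operatorname{coker}\iota$ cut out by the last condition in \eqref{conds}.

(a) By \eqref{seq}, the lattice $(\Z^\cA)^\Gamma/M^\Gamma$ has index $g\,\#\Xi_0$ in $(\Pic V^\circ_{\bar k})^\Gamma$. We first compute the integral defining $\alpha$ with respect to the dual of this sublattice.

The dual cone has coordinates $y_{ij}\ge0$ for $0\le i\le r$ and $1\le j\le b_i$. They are subject to the condition that $y=n_i^{-1}\sum_jy_{ij}$ is the same for all $i\ge1$. On the dual lattice, $y$ takes all values in $g^{-1}\Z$. By \eqref{can}, the anticanonical class is the linear form $\sum_jy_{0j}+2y$. So the integral is
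\[
g\int_0^\infty e^{-2y}\prod_{i\ge1}\frac{(n_iy)^{b_i-1}}{(b_i-1)!}\,dy=\frac{g\,\kappa\,J!}{2^{J+1}}.
\]
Dividing by the index and by $(b-1)!$ gives (a).

(b) By Lemma \ref{pic} and the Hochschild--Serre spectral sequence,
\[
\Br V^\circ/\Br k=H^1(k,\Pic V^\circ_{\bar k})=\ker\big(H^2(k,M)\to H^2(k,\Z^\cA)\big).
\]
Here $H^2(k,M)$ is the algebraic Brauer group of $U$ modulo $\Br k$. By Shapiro's lemma, the class $(\psi,\chi)$ corresponds to the stated sum of corestrictions of cyclic algebras. Its image in $H^2(k,\Z^\cA)=\prod_{i\ge0}\Xi(E_i)$ has components $\psi_0$ and $\psi_i\cdot\bar\chi_i\circ N_{E_i/K_i}$.

So the kernel consists of the pairs satisfying $\psi_0=1$ and \eqref{conds}, modulo $\iota(\Xi(k))$. By Lemma \ref{finite}, each class meets $\mathcal P$ in one coset of $\iota(H^1(k,\widehat T))$. This proves (b).
\end{proof}

\subsection{End of the proof of Peyre's conjecture}

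By \eqref{rank},
\[
\tau_H=\Lambda_V^*|\Delta_k|^{-n/2}\prod_{v\in S}\tau_v\prod_{v\notin S}\Lambda_{V,v}(1)^{-1}\tau_v.
\]
This measure is carried by $V^\circ(\Ad)$. Indeed, for almost all $v$, both $\tau_v(U(k_v))$ and $\tau_v(V^\circ(\fo_v))$ equal
\[
\tau_v(U(\fo_v))+\#\cA^{\mathrm{Frob}_v}/q_v+O(q_v^{-3/2}).
\]
For the first this follows from \eqref{local}, and for the second from counting points modulo $v$. The Borel--Cantelli lemma then applies.

By local class field theory, the exponential of the Brauer--Manin pairing with the class in Lemma \ref{ab}(b) is $\prod_v\psi_v(\xi)\bar\chi_v(x)$. That lemma and the orthogonality of characters now give
\[
I=\frac1{\#\Xi_0}\sum_{\mathfrak b\in\Br V^\circ/\Br k}\int_{V^\circ(\Ad)}\varphi(P)\,e^{2\pi i\langle\mathfrak b,P\rangle}d\tau_H=\frac\beta{\#\Xi_0}\int_{V^\circ(\Ad)^{\Br}}\varphi\,d\tau_H.
\]
With Lemma \ref{ab}(a) and \eqref{rank}, this shows that $c_0=\alpha\beta\int_{V^\circ(\Ad)^{\Br}}\varphi\,d\tau_H$. So Theorem \ref{main} follows from Theorem \ref{count}.\qed

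\begin{proof}[Proof of Corollary \ref{cor}]
The group $\Br V^\circ/\Br k$ is finite. So $V^\circ(\Ad)^{\Br}$ is open in $V^\circ(\Ad)$, and by Harari's formal lemma \cite[\S2.6]{Ha} it is dense in $\widetilde V(\Ad)^{\Br}$.

Take a point of $V^\circ(\Ad)^{\Br}$ and a finite set of places $S$. After a small perturbation, its components at $S$ lie in $U$. Choose $\varphi\ge0$ positive at this point and supported where the components at $S$ are close to the given ones. Non-empty open subsets of $V^\circ(\Ad)$ have positive measure. So the constant in Theorem \ref{main} is positive, and $U(k)$ meets the support of $\varphi$.
\end{proof}

\end{document}
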